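\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{1.\Alph{known}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\Large\bf Proper holomorphic mappings between\\[4pt]
Fock-Bargmann-Hartogs domains of arbitrary dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{13cm}
{\bf Abstract.} {\small Let
$D_{n,m}(\mu)=\{(z,w)\in\C^n\times\C^m:\|w\|^2<e^{-\mu\|z\|^2}\}$.
Proper holomorphic mappings between these domains have been classified in
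equal dimensions and, for $C^2$ mappings, from $D_{n,1}(\mu)$ to
$D_{n',1}(\mu)$ with $n'<2n$. We classify them in all dimensions. A proper
mapping of codimension $\kappa$ which is of class $C^{\kappa+1}$ near one
boundary point is, up to an automorphism, the product of a dilation in $z$
and a Veronese mapping in $w$. For $m\geq2$ the same holds for local CR
mappings. We also prove that no finite order of smoothness suffices in
all codimensions: for every $r$ there are other proper embeddings of class
$C^r$ up to the boundary. The same construction gives non-rational proper
holomorphic mappings between balls of class $C^r$ on the closed ball.}
\end{minipage}
\end{center}

\section{Introduction}

By a theorem of Alexander \cite{Ale}, the only proper holomorphic
self-mappings of the unit ball $\B^N\subset\C^N$, $N\geq2$, are its
automorphisms. When the target has larger dimension, boundary regularity
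becomes decisive. L{\o}w \cite{Low}, Forstneri\v{c} \cite{F86} and Dor
\cite{Dor} constructed proper mappings between balls which are not smooth
up to the boundary, and Stens{\o}nes \cite{Ste} obtained H\"older
continuous ones. Sufficiently smooth mappings are rigid.

\begin{known}[Forstneri\v{c} \cite{F89}]\label{A}
Let $N'>N\geq2$. A proper holomorphic mapping $\B^N\to\B^{N'}$ of class
$C^{N'-N+1}$ up to the boundary is rational.
\end{known}

Huang \cite{H99} showed that $C^2$ is enough when $N'<2N-1$. It is a
well-known question whether some finite order of smoothness is enough in
every codimension.

This article concerns the Fock-Bargmann-Hartogs domains
$$D_{n,m}(\mu)=\{(z,w)\in\C^n\times\C^m:\|w\|^2<e^{-\mu\|z\|^2}\},
\qquad n,m\geq1,\ \mu>0 .$$
They have real-analytic strongly pseudoconvex boundary, but they contain
$\C^n\times\{0\}$ and so are neither bounded nor hyperbolic.

\begin{known}[Kim-Ninh-Yamamori \cite{KNY}]\label{B}
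${\rm Aut}(D_{n,m}(\mu))$ is generated by the mappings
$(z,w)\mapsto(Uz,U'w)$, where $U\in\mathcal U(n)$ and $U'\in\mathcal U(m)$
are unitary, and
$$\varphi_v(z,w)=\big(z+v,\;e^{-\mu\ip zv-\mu\|v\|^2/2}w\big),\qquad v\in\C^n .$$
\end{known}

\begin{known}[Tu-Wang \cite{TW14}]\label{C}
If $n+m=n'+m'$ and $m\geq2$, then every proper holomorphic mapping
$D_{n,m}(\mu)\to D_{n',m'}(\mu')$ is biholomorphic.
\end{known}

Kodama \cite{Kod} proved a localization principle for biholomorphisms in
this setting. The equidimensional case with $m=1$ was settled by Tu-Wang
\cite{TW19} and Kodama-Shimizu \cite{KS}. Equidimensional results for
related domains are due to Bi-Tu \cite{BT} and Xiao \cite{Xiao}. In
positive codimension the best result we know of is the following.

\begin{known}[Tu-Wang \cite{TW19}]\label{D}
If $n'<2n$, then every proper holomorphic mapping
$D_{n,1}(\mu)\to D_{n',1}(\mu)$ of class $C^2$ up to the boundary is, up
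to automorphisms, $(z,w)\mapsto(\sqrt k z,0,w^k)$ for a positive integer $k$.
\end{known}

We remove all restrictions on the dimensions. Throughout, $N=n+m$ and
$N'=n'+m'$. For a positive integer $k$ let
$H_k(w)=(\sqrt{k!/\alpha!}\,w^\alpha)_{|\alpha|=k}$, so that
$\ip{H_k(w)}{H_k(\omega)}=\ip w\omega^k$. If
\begin{equation}\label{dims}
n'\geq n\qquad\text{and}\qquad m'\geq\binom{m+k-1}{k},
\end{equation}
then
$$F_k(z,w)=\Big(\big(\sqrt{k\mu/\mu'}\,z,0\big),\big(H_k(w),0\big)\Big)
\in\C^{n'}\times\C^{m'}$$
maps $D_{n,m}(\mu)$ properly into $D_{n',m'}(\mu')$. We call a mapping
\emph{standard} if it equals $\varphi\circ F_k$ for some $k$ satisfying
\eqref{dims} and some $\varphi\in{\rm Aut}(D_{n',m'}(\mu'))$.

\begin{thm}\label{T1}
Let $F:D_{n,m}(\mu)\to D_{n',m'}(\mu')$ be a proper holomorphic mapping
which is of class $C^{N'-N+1}$ up to the boundary near one boundary point.
Then $F$ is standard.
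\end{thm}

In particular, such a mapping exists exactly when $n'\geq n$ and
$m'\geq m$. If $m\geq2$ and $m'<m(m+1)/2$, it is a linear embedding
followed by an automorphism, and $F_2$ shows that this bound on $m'$ is
sharp.

Smoothness is used only to find one boundary point across which $F$
extends holomorphically. For $N'=N$ such a point always exists
\cite[Theorem 2.5]{TW14}. For $m=m'=1$ both boundaries are locally
spherical, so \cite{H99} supplies such a point for $C^2$ mappings when
$n'<2n$. Thus the proof also recovers Theorems \ref{C} and \ref{D}.

For $m\geq2$ the rigidity is local.

\begin{thm}\label{T2}
Let $m\geq2$ and $N'\geq N$. Every nonconstant CR mapping of class
$C^{N'-N+1}$ from a connected open subset of $bD_{n,m}(\mu)$ into
$bD_{n',m'}(\mu')$ is the restriction of a standard mapping.
\end{thm}

\noindent{\bf Example.} A local branch of $(\sqrt\lambda z,w^\lambda)$,
with $\lambda>0$ not an integer, maps a piece of $bD_{n,1}(\mu)$ into
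$bD_{n,1}(\mu)$. Hence Theorem \ref{T2} fails for $m=1$.

\vskip 6pt
Theorems \ref{C} and \ref{D} suggest that Theorem \ref{T1} might hold with
no boundary hypothesis, or at least for $C^2$ mappings. Both statements
are false, and the required smoothness tends to infinity with the
codimension.

\begin{thm}\label{T3}
For all positive integers $n,m,r$ there is an integer $\kappa_0$ with the
following property. If $n'\geq n$, $m'\geq m$ and $N'-N\geq\kappa_0$, then
there is a proper holomorphic embedding $D_{n,m}(\mu)\to D_{n',m'}(\mu')$
which is of class $C^r$ on $\overline{D_{n,m}(\mu)}$ and is not standard.
\end{thm}

The construction also works for $n=0$. It then gives a negative answer to
the question following Theorem \ref{A}.

\begin{thm}\label{T4}
For all $N\geq2$ and $r\geq1$ there are an integer $N'$ and a proper
holomorphic embedding $\B^N\to\B^{N'}$ which is of class $C^r$ on
$\overline{\B^N}$ and is not rational.
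\end{thm}

We do not determine the least order of smoothness that suffices in a given
positive codimension.

The proofs run as follows. The boundary of $D_{n,m}(\mu)$ is a circle
bundle over $\C^n\times\mathbf P^{m-1}$. It is not algebraic, but the
Taylor coefficients of its polarized defining function in one set of
variables are polynomials in the other. This lets us adapt the
algebraicity arguments of Forstneri\v{c} \cite{F89}, Huang \cite{H94},
Zaitsev \cite{Zai} and Coupet-Meylan-Sukhov \cite{CMS}. We find that the
base components of $F$ are algebraic in the logarithm of the fibre
coordinate. They are also meromorphic or algebraic in the fibre coordinate
itself, so they are constant on fibres. What remains is a holomorphic
isometry, which we identify by arguments in the spirit of Calabi
\cite{Cal}, Umehara \cite{Ume} and Huang-Yuan \cite{HY}. This proves
Theorems \ref{T1} and \ref{T2}.

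For Theorems \ref{T3} and \ref{T4} we construct a $C^r$ holomorphic
mapping $f$ with $\|f\|=1$ on the boundary. As in \cite{Low,F86}, we
repeatedly add peak functions pointing in mutually orthogonal directions.
As in the iterations of Nash \cite{Nash} and K\"all\'en \cite{Kal} for
isometric embeddings, the gain at each step is weighed against the change
of scale. The point is to reduce the defect $1-\|f\|^2$ by an arbitrarily
high power of the ratio of two successive scales. We achieve this by taking
the new directions orthogonal to a high-order jet of $f$, and by absorbing
the Taylor polynomials of the defect into positive Hermitian matrices. The
latter device is reminiscent of the positivity theorem of Catlin-D'Angelo
\cite{CD}.

\section{Preliminaries}

\subsection{The invariant kernel}

After rescaling $z$ we may assume $\mu=\mu'=1$. Write $D=D_{n,m}(1)$ and
$Y=bD$; primes refer to the target. For $p=(z,w)$ and $q=(\zeta,\omega)$ put
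$$K(p,q)=\ip w\omega e^{\ip z\zeta},$$
so that $D=\{K(p,p)<1\}$. The group $\G$ generated by the mappings in
Theorem \ref{B} consists of the mappings $(z,w)\mapsto\varphi_v(Uz,U'w)$.
They are defined on $\C^N$, are linear in $w$, and preserve $K(p,q)$ and
$\|z-\zeta\|$. The group is transitive on $Y$, and the stabilizer of
$o=(0,e_1)$ is $\mathcal U(n)\times\mathcal U(m-1)$.

Checking on generators, one sees that for each $\gamma\in\G$ there is
$\gamma'\in\G'$ with $F_k\circ\gamma=\gamma'\circ F_k$. So being standard
is unaffected by automorphisms on either side. A standard mapping satisfies
\begin{equation}\label{power}
K'(F(p),F(p))=K(p,p)^k .
\end{equation}

\subsection{Algebraicity of local mappings}

We use two known results. A holomorphic function $\psi$ is
\emph{algebraic} if $A(x,\psi(x))\equiv0$ for a nonzero polynomial $A$, and
a mapping is algebraic if its components are. Restrictions of algebraic
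functions to affine subspaces are algebraic.

\begin{lem}[Huang \cite{H94}; see also \cite{BX}]\label{huang}
Let $N'\geq N\geq2$. A CR mapping of class $C^{N'-N+1}$ between
real-analytic strongly pseudoconvex hypersurfaces in $\C^N$ and $\C^{N'}$
is real-analytic on a dense open subset, and so extends holomorphically
across that subset.
\end{lem}

\begin{lem}[{Bochner-Martin \cite[Chapter IX]{BM}}]\label{sep}
A holomorphic function on a polydisc which is algebraic in each variable
separately is algebraic.
\end{lem}

Near $o$ we use coordinates $(x,\tau)$ defined by
$$w=e^\tau(1,u),\qquad x=(z,u)\in\C^n\times\C^{m-1}.$$
For $y=(\zeta,\eta)\in\C^n\times\C^{m-1}$ put
$\chi(x,y)=z\cdot\zeta+\log(1+u\cdot\eta)$, where the dot is the bilinear
product. Then $Y$ is given by $\tau+\bar\tau+\chi(x,\bar x)=0$.

In the rest of this subsection $F$ is a holomorphic germ at $o$ with
$F(o)=o'$ and $F(Y)\subset Y'$. In the corresponding target coordinates
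write $F=(\Phi,T)$, where $\Phi=(g,h)$ takes values in
$\C^{n'}\times\C^{m'-1}$. Let
$\bar\Phi(y,\sigma)=\overline{\Phi(\bar y,\bar\sigma)}$, and define $\bar T$
likewise. Complexifying the inclusion $F(Y)\subset Y'$ gives
\begin{equation}\label{pol}
T(x,\tau)+\bar T(y,\sigma)+\chi'\big(\Phi(x,\tau),\bar\Phi(y,\sigma)\big)=0
\quad\text{whenever }\tau+\sigma+\chi(x,y)=0 .
\end{equation}

\begin{lem}\label{segre}
The mapping $x\mapsto\Phi(x,0)$ is algebraic.
\end{lem}

\begin{proof}
Taking $y=0$ and $\tau=\sigma=0$ in \eqref{pol} gives $T(x,0)=0$. For
$X\in\C^{N'-1}$ set
$$\Pi(x,X,y)=\bar T\big(y,-\chi(x,y)\big)
+\chi'\big(X,\bar\Phi(y,-\chi(x,y))\big).$$
As a power series in $y$, $\chi(x,y)$ has no constant term and its
coefficients are polynomials in $x$. The same is true of $\chi'$. Hence
the Taylor coefficients of $\Pi$ in $y$ are polynomials in $(x,X)$. By
\eqref{pol} they vanish on the graph $X=\Phi(x,0)$, and therefore on its
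Zariski closure $\Gamma$, which is irreducible.

Suppose that $\Phi(\cdot,0)$ is not algebraic. Then $\dim\Gamma>N-1$, so
$\Gamma\cap\{x=0\}$ contains a nonconstant holomorphic curve
$(0,X(\lambda))$ with $X(0)=0$. We have $\Pi(0,X(\lambda),y)=0$. Since
$\bar T(y,0)=0$, this says that $\chi'(X(\lambda),\bar\Phi(y,0))=0$.
Conjugating, we get
$$\chi'\big(\Phi(x,0),\overline{X(\lambda)}\big)=0
\qquad\text{for all small }x,\lambda .$$
The Taylor coefficients of $\chi'(X,\overline{X(\lambda)})$ in
$\bar\lambda$ are polynomials in $X$. They vanish on the graph, hence on
$\Gamma$, and in particular along our curve. Thus
$\chi'(X(\lambda),\overline{X(\lambda)})=0$. But $\chi'(X,\bar X)>0$ for
$X\neq0$, a contradiction.
\end{proof}

\begin{lem}\label{alg}
The mapping $\Phi$ is algebraic in the coordinates $(x,\tau)$. If
$m\geq2$, it is also algebraic in the coordinates $(z,w)$.
\end{lem}

\begin{proof}
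Let $\psi$ be a component of $\Phi$. For $x$ and $(y,\sigma)$ in small
polydiscs put $\psi_{y,\sigma}(x)=\psi(x,-\sigma-\chi(x,y))$. This is the
restriction of $\psi$ to $\{K(\cdot,q)=1\}$, where $q$ has coordinates
$(\bar y,\bar\sigma)$.

Suppose first that $q\in Y$. Choose $\gamma\in\G$ and $\gamma'\in\G'$ with
$\gamma(o)=q$ and $\gamma'(o')=F(q)$, and apply Lemma \ref{segre} to
$\gamma'^{-1}\circ F\circ\gamma$. The automorphisms preserve the kernels
and act birationally on $x$ and $x'$. So $\psi_{y,\sigma}$ is algebraic.

Let $Z_j$ be the set of $(y,\sigma)$ for which the functions
$x^\alpha\psi_{y,\sigma}^i$, $|\alpha|+i\leq j$, are linearly dependent.
It is a complex analytic set, being defined by the vanishing of minors of a
matrix of Taylor coefficients. The sets $Z_j$ cover a real hypersurface. By
Baire's theorem one of them contains an open piece of it, and so is the
whole polydisc. Thus every $\psi_{y,\sigma}$ is algebraic.

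Fix a small $\eps>0$. The choices $y=0$ and $y=(\eps e_1,0)$ show that
$\psi$ is algebraic on the hyperplanes $\tau={\rm const}$ and
$\tau+\eps z_1={\rm const}$. In the coordinates
$(\tau,\tau+\eps z_1,z_2,\dots,z_n,u)$ every coordinate line lies in one
of these hyperplanes. Lemma \ref{sep} gives the first assertion.

If $m\geq2$, the choices $y=0$ and $y=(0,\eps e_1)$ give the hyperplanes
$w_1={\rm const}$ and $w_1+\eps w_2={\rm const}$ of the $(z,w)$-space.
Since $x$ is a rational function of $(z,w)$, the function $\psi$ is
algebraic on them. Lemma \ref{sep} applies in the same way.
\end{proof}

\begin{lem}\label{split}
Suppose that $F$ is nonconstant and $\Phi$ does not depend on $\tau$. Then
there is a real number $k>0$ such that
$$T=k\tau,\qquad g(x)\cdot\bar g(y)=k\,z\cdot\zeta,\qquad
1+h(x)\cdot\bar h(y)=(1+u\cdot\eta)^k .$$
\end{lem}

\begin{proof}
Setting $y=0$ in \eqref{pol} gives $T(x,\tau)=-\bar T(0,-\tau)$, so $T$
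depends only on $\tau$. Differentiating \eqref{pol} in $\tau$ gives
$T_\tau(\tau)=\bar T_\sigma(-\tau-\chi(x,y))$. As $\chi$ is nonconstant,
$T_\tau$ is a real constant $k$. Therefore $T=k\tau$ and
\begin{equation}\label{iso}
\chi'(\Phi(x),\bar\Phi(y))=k\chi(x,y).
\end{equation}
Taking $y=\bar x$ shows that $k\geq0$, and that $k=0$ would make $F$
constant.

Fix $y$, and restrict $x$ to a complex line through $0$. By Lemma
\ref{alg} the functions
$$A=g(x)\cdot\bar g(y)-k\,z\cdot\zeta,\qquad B_1=1+u\cdot\eta,\qquad
B_2=1+h(x)\cdot\bar h(y)$$
continue to meromorphic functions on one compact Riemann surface. By
\eqref{iso}, $dA=k\,dB_1/B_1-dB_2/B_2$. The right side has at most simple
poles, whereas a pole of $A$ would be a multiple pole of $dA$. So $A$ is
constant, and it vanishes at $x=0$. The last identity now follows from
\eqref{iso}.
\end{proof}

\subsection{Estimates near the boundary}

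In Sections 2.3--2.5 we allow $n=0$, in which case $D=\B^m$, and we assume
$N\geq2$. We fix an integer $d\geq1$. The letters $c,C$ denote positive
constants that \emph{depend only on $n,m,d$}, and $A\asymp B$ means
$cB\leq A\leq CB$.

For $0<\ell\leq1$ define the $\G$-invariant sets
$$\Omega_\ell=\{p:K(p,p)<1+\ell^2\},\qquad
M_\ell=\{(p,q)\in\Omega_\ell\times\Omega_\ell:K(p,q)=1\}.$$
The set $M_\ell$ is symmetric and contains $(p,p)$ for $p\in Y$. A
\emph{Hermitian kernel} is a function $\E(p,q)$, holomorphic in $p$, with
$\E(q,p)=\overline{\E(p,q)}$. For a holomorphic mapping $P$ and a
Hermitian kernel $\E$ we write
$$|P|_\ell=\sup_{\Omega_\ell}\|P\|,\qquad[\E]_\ell=\sup_{M_\ell}|\E| .$$

Put $\rho(p,q)=\|z-\zeta\|+|1-K(p,q)|^{1/2}$. Now $K(p,q)$ is the inner
product of the images of $p$ and $q$ under
$(z,w)\mapsto w\otimes\bigoplus_jz^{\otimes j}/\sqrt{j!}$, which sends
$\overline D$ into the closed unit ball of a Hilbert space. On that ball
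$|1-\ip\cdot\cdot|^{1/2}$ satisfies the triangle inequality
\cite[Proposition 5.1.2]{Rud}. So $\rho$ satisfies the triangle inequality
on $\overline D$ and is an invariant metric on $Y$. For $p\in\Omega_\ell$
and $a\in Y$ let
$$p^*=\big(z,(1+\ell^2)^{-1/2}w\big)\in D,\qquad
R_a(p)=1+\rho(p^*,a)/\ell .$$

The mapping $(z,w)\mapsto(z,e^{\|z\|^2/2}w)$ identifies $Y$ with
$\C^n\times S^{2m-1}$. We give $Y$ the product measure $da$, which is
$\G$-invariant. At $o$ we now use the coordinates
$$\xi=(z,w_2,\dots,w_m),\qquad t=1-w_1,$$
with weight $1$ for $\xi$ and weight $2$ for $t$.

\begin{lem}\label{geom}
Let $p\in\Omega_\ell$ and $a,b\in Y$.

{\rm(a)} $|R_a(p)-R_b(p)|\leq\rho(a,b)/\ell\leq R_a(p)+R_b(p)$. If
$(p,q)\in M_\ell$, then $R_a(p)\asymp R_a(q)$.

{\rm(b)} $R_o(p)\asymp1+(\|z\|+|t|^{1/2})/\ell$ and
$\|\xi\|\leq C\ell R_o(p)$.

{\rm(c)} A ball of radius $\lambda$ in $Y$ has measure at most
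$C\lambda^{2N}$, and at least $c\lambda^{2N}$ if $\lambda\leq1$. Moreover
$\int_YR_a(p)^{-2N-1}da\leq C\ell^{2N}$.
\end{lem}

\begin{proof}
(a) The first assertion is the triangle inequality. If $(p,q)\in M_\ell$,
then
$$1=|K(p,q)|^2\leq K(p,p)K(q,q)e^{-\|z-\zeta\|^2}$$
gives $\|z-\zeta\|^2\leq2\ell^2$. Also $K(p^*,q^*)=(1+\ell^2)^{-1}$. Hence
$\rho(p^*,q^*)\leq3\ell$.

(b) We have $K(p,o)=w_1$ and $|K(p,o)-K(p^*,o)|\leq\ell^2/2$. Furthermore
$\sum_{i\geq2}|w_i|^2\leq1+\ell^2-|w_1|^2\leq\ell^2+2|t|$.

(c) For $(z,w)\in Y$ and $\sigma=e^{\|z\|^2/2}w$ we have
$|w_1-\sigma_1|\leq\|z\|^2/2$. So
$\rho((z,w),o)\asymp\|z\|+|1-\sigma_1|^{1/2}$. The set
$\{|1-\sigma_1|<\lambda^2\}\subset S^{2m-1}$ has measure
$\asymp\lambda^{2m}$ for $\lambda\leq1$ \cite[Proposition 5.1.4]{Rud}.
This gives the bounds for balls. By (a), the set $\{a:R_a(p)\leq2^j\}$ has
diameter at most $2^{j+1}\ell$. Summing over $j$ gives the integral bound.
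\end{proof}

Define
$$V(p)=\bigoplus_{i+2j<d}(\xi/\ell)^{\otimes i}\,(t/\ell^2)^j\in\C^J ,$$
where $J$ depends only on $N$ and $d$. Up to powers of $\ell$, the
components of $V$ are the monomials of weight less than $d$, and the first
component is $1$. The stabilizer of $o$ acts on $V$ by unitary matrices.

For each $a\in Y$ choose $\gamma_a\in\G$ with $\gamma_a(o)=a$, taking
$\gamma_o={\rm id}$, and put $V_a=V\circ\gamma_a^{-1}$. Let $\T_oP$ be the
part of weight less than $d$ of the Taylor series of $P$ at $o$, and put
$\T_aP=\T_o(P\circ\gamma_a)\circ\gamma_a^{-1}$. The operator $\T_a$ is
linear and does not depend on $\ell$. The values of $\T_aP$ lie in a
linear subspace of dimension at most $J$.

\begin{lem}\label{taylor}
Let $0<\ell\leq L\leq1$ and $a\in Y$.

{\rm(a)} If $P:\Omega_L\to\C^\nu$ is bounded and holomorphic, then
$$\|P(p)-\T_aP(p)\|\leq C|P|_L(\ell/L)^dR_a(p)^d\qquad(p\in\Omega_\ell),$$
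with $C$ independent of $\nu$.

{\rm(b)} If $\E$ is a Hermitian kernel on $\Omega_L\times\Omega_L$ with
$[\E]_L<\infty$, then there is a Hermitian matrix $E_a$ with
$\|E_a\|\leq C[\E]_L$ and
$$|\E(p,q)-\ip{E_aV_a(p)}{V_a(q)}|\leq C[\E]_L(\ell/L)^dR_a(p)^d
\qquad((p,q)\in M_\ell).$$
\end{lem}

\begin{proof}
By invariance we may take $a=o$.

(a) For small $c$ the polydisc $|\xi_i|<cL$, $|t|<c^2L^2$ lies in
$\Omega_L$. By Cauchy's estimates, the coefficient of a monomial of weight
$j$ has norm at most $|P|_L(cL)^{-j}$. Put
$\lambda=(\|\xi\|+|t|^{1/2})/L$, so that $\lambda\leq C(\ell/L)R_o(p)$. If
$\lambda\leq c/2$, the terms of weight at least $d$ add up to at most
$C|P|_L\lambda^d$. If $\lambda>c/2$, then $\|P(p)\|$ and $\|\T_oP(p)\|$
are each at most $C|P|_L\lambda^d$.

(b) Let $\eta=(\zeta,\omega_2,\dots,\omega_m)$. On the polydisc
$|\xi_i|,|\eta_i|<cL$, $|t|<c^2L^2$, the equation $K(p,q)=1$ has the unique
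solution
$$\bar\omega_1=w_1^{-1}\Big(e^{-\ip z\zeta}-\sum_{i\geq2}w_i\bar\omega_i\Big),$$
and $|1-\omega_1|\leq Cc^2L^2$. For small $c$ these pairs lie in $M_L$.
So $\E$ defines a holomorphic function of $(\xi,t,\bar\eta)$ on this
polydisc, bounded by $[\E]_L$. Give $\bar\eta$ weight $1$ and repeat the
argument of (a) with $\lambda=(\|\xi\|+|t|^{1/2}+\|\eta\|)/L$, using
$R_o(q)\asymp R_o(p)$. We obtain a polynomial of weight less than $d$ that
approximates $\E$ as required. Since $\ell\leq L$, it can be written as
$\ip{EV(p)}{V(q)}$ with $\|E\|\leq C[\E]_L$. Exchanging $p$ and $q$ and
conjugating shows that the adjoint $E^*$ satisfies the same estimate. Take
$E_o=(E+E^*)/2$.
\end{proof}

\subsection{Peak mappings}

Let $s=d+N+1$ and define
$$\phi(p)=w_1(1+t/\ell^2)^{-s},\qquad\Psi=\phi V,\qquad
\phi_a=\phi\circ\gamma_a^{-1},\qquad\Psi_a=\Psi\circ\gamma_a^{-1}.$$
On $\Omega_\ell$ we have ${\rm Re}\,t>-\ell^2/2$, so these mappings are
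holomorphic there. Neither $\phi_a$ nor $\ip{\Psi_a(p)}{\Psi_a(q)}$ depends
on the choice of $\gamma_a$. Note that $\phi_a$ is the first component of
$\Psi_a$.

\begin{lem}\label{peak}
{\rm(a)} $\|\Psi_a(p)\|\leq CR_a(p)^{-d-2N-2}$ on $\Omega_\ell$.

{\rm(b)} If $0<\eps<1$, $\rho(a,b)\leq\eps\ell$ and $(p,q)\in M_\ell$, then
$$|\ip{\Psi_b(p)}{\Psi_b(q)}-\ip{\Psi_a(p)}{\Psi_a(q)}|
\leq C\eps R_a(p)^{-2N-1},$$
and the same holds with $\phi$ in place of $\Psi$.

{\rm(c)} There are numbers $I_0,I_1\asymp\ell^{2N}$ such that, for all
$(p,q)\in M_\ell$,
$$\int_Y\phi_a(p)\overline{\phi_a(q)}\,da=I_0,\qquad
\int_Y\ip{\Psi_a(p)}{\Psi_a(q)}\,da=I_1 .$$
\end{lem}

\begin{proof}
In (a) and (b) we take $a=o$ and write $R=R_o(p)$. On $\Omega_\ell$,
\begin{equation}\label{basic}
\|w\|\leq\sqrt2\,e^{-\|z\|^2/2},\qquad
|1+t/\ell^2|\geq\tfrac15(1+|t|/\ell^2).
\end{equation}

(a) If $|t|\leq1/2$, then
$\|z\|^2\leq\log\big((1+\ell^2)/|w_1|^2\big)\leq\ell^2+4|t|$, so
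$R^2\leq C(1+|t|/\ell^2)$. If $|t|>1/2$, then
$|\phi(p)|\leq C\ell^{2s}e^{-\|z\|^2/2}$ and $R\leq C(1+\|z\|)/\ell$. In
both cases $|\phi(p)|\leq CR^{-2s}$. Also $\|V(p)\|\leq CR^d$ by Lemma
\ref{geom}(b).

(b) Write $b=\varphi_v(0,\sigma)$ with $\|\sigma\|=1$. Then
$\|v\|\leq\eps\ell$ and $|1-\sigma_1|\leq C\eps^2\ell^2$, and hence
$\|\sigma-e_1\|\leq C\eps\ell$. Choose a unitary $U$ with $Ue_1=\sigma$ and
$\|U-{\rm Id}\|\leq C\eps\ell$. We may take $\gamma_b$ so that
$$\tilde p:=\gamma_b^{-1}(p)=(z-v,\;\lambda U^{-1}w),\qquad
\lambda=e^{\ip zv-\|v\|^2/2}.$$
By \eqref{basic},
$|\lambda-1|\,\|w\|\leq C(\|z\|\|v\|+\|v\|^2)\leq C\eps\ell^2R$. Moreover
$$\tilde w_1-w_1=(\lambda-1)\ip w\sigma+w_1(\bar\sigma_1-1)
+\sum_{i\geq2}w_i\bar\sigma_i .$$
Together with $\|\xi\|\leq C\ell R$ this gives
$$\|\tilde\xi-\xi\|\leq C\eps\ell R,\qquad|\tilde t-t|\leq C\eps\ell^2R .$$
As a function of $w_1$ on the disc $|w_1|^2<1+\ell^2$, $\phi$ is bounded by
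$C$ and its derivative by $C\ell^{-2}$. It follows that
$$\|\Psi_b(p)-\Psi_o(p)\|=\|\Psi(\tilde p)-\Psi(p)\|\leq C\eps R^{d+1},$$
and the same bound holds at $q$. By Lemma \ref{geom}(a) the weights $R_o$
and $R_b$ at $p$ and $q$ are all comparable. Multiplying by the bound in
(a) proves (b).

(c) By (a) and Lemma \ref{geom}(c), each integral converges locally
uniformly on $\Omega_\ell\times\Omega_\ell$ to a $\G$-invariant Hermitian
kernel $I(p,q)$. The fibres of $\Omega_\ell$ over $\C^n$ are balls, so we
can expand $I=\sum I_{ij}$, with $I_{ij}$ homogeneous of degree $i$ in $w$
and of degree $j$ in $\bar\omega$. Each $I_{ij}$ is invariant because $\G$
acts linearly on the fibres. Invariance under $w\mapsto e^{i\vartheta}w$
removes the terms with $i\neq j$. By transitivity $I_{jj}(p,p)$ is a
constant $c_j$ on $Y$, so it equals $c_jK(p,p)^j$ by homogeneity.
Polarization gives $I=\sum_jc_jK^j$, which is constant on $M_\ell$.

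Now evaluate at $p=q=o$. We have $I_0\leq I_1\leq C\ell^{2N}$. Since
$|\phi_a(o)|\geq c$ for $\rho(a,o)<\ell/2$, we also have
$I_0\geq c\ell^{2N}$.
\end{proof}

\subsection{The correction step}

\begin{lem}\label{step}
There is a constant $c_0=c_0(n,m,d)\in(0,1)$, and for each $\eps\in(0,1)$
an integer $\nu=\nu(n,m,d,\eps)$, with the following property. Let
$0<\ell\leq L\leq1$ and $0<\delta'\leq\delta/2$. Let $\E$ be a Hermitian
kernel on $\Omega_L\times\Omega_L$ with $[\E]_L\leq c_0\delta$, and let
$f:\Omega_L\to\C^\nu$ be holomorphic with
$$\|f(p)-\T_af(p)\|\leq\beta R_a(p)^d\qquad(p\in\Omega_\ell,\ a\in Y).$$
Then there is a holomorphic mapping $P:\Omega_\ell\to\C^\nu$, with first
component zero, such that
\begin{align}
|P|_\ell&\leq C\eps^{-N}\delta^{1/2},\label{s1}\\
|\ip{f(p)}{P(q)}|&\leq C\eps^{-N}\beta\delta^{1/2},\label{s2}\\
|\ip{P(p)}{P(q)}-(\delta-\delta')-\E(p,q)|
&\leq C\delta\big(\eps+(\ell/L)^d\big),\label{s3}
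\end{align}
where \eqref{s2} and \eqref{s3} hold for $(p,q)\in M_\ell$.
\end{lem}

\begin{proof}
Let $\mathcal A\subset Y$ be a maximal $\eps\ell$-separated set. It is
locally finite. Assigning each point of $Y$ to a nearest point of
$\mathcal A$ partitions $Y$ into Borel sets $Y_a$, $a\in\mathcal A$. Each
$Y_a$ lies between the balls about $a$ of radii $\eps\ell/2$ and
$\eps\ell$, so its measure is $|Y_a|\asymp(\eps\ell)^{2N}$. Lemma
\ref{geom} gives
\begin{equation}\label{sum}
\sum_{a\in\mathcal A}R_a(p)^{-2N-1}\leq C\eps^{-2N}\qquad(p\in\Omega_\ell).
\end{equation}
Hence, by Lemma \ref{peak}(b) and (c), on $M_\ell$ we have
\begin{equation}\label{riem}
\Big|\sum_a\frac{|Y_a|}{I_0}\phi_a(p)\overline{\phi_a(q)}-1\Big|
+\Big|\sum_a\frac{|Y_a|}{I_1}\ip{\Psi_a(p)}{\Psi_a(q)}-1\Big|\leq C\eps .
\end{equation}

With $E_a$ as in Lemma \ref{taylor}(b), put
$$S_a=|Y_a|\Big(\frac{\delta-\delta'}{I_1}\,{\rm Id}+\frac1{I_0}E_a\Big).$$
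Since $I_0\asymp I_1$ and $\|E_a\|\leq Cc_0\delta$, the Hermitian matrix
$S_a$ is positive definite if $c_0$ is small. Also
$\|S_a\|\leq C\eps^{2N}\delta$.

Let $\Lambda=\eps^{-2N-1}$. Call two distinct points $a,b\in\mathcal A$
\emph{neighbours} if $\rho(a,b)\leq\Lambda\ell$. By Lemma \ref{geom}(c),
each point has at most $C(\Lambda/\eps)^{2N}$ neighbours. Fix an integer
$\nu\geq1+2J+CJ(\Lambda/\eps)^{2N}$. Enumerate $\mathcal A$, and choose
successively linear isometries $\iota_a:\C^J\to\C^\nu$ whose images are
orthogonal to
\begin{itemize}
\item the first coordinate vector,
\item all values of $\T_af$,
\item the images of the $\iota_b$ already chosen for neighbours $b$ of $a$.
\end{itemize}
The choice of $\nu$ leaves enough room for this. Define
$$P=\sum_{a\in\mathcal A}Q_a,\qquad Q_a=\iota_aS_a^{1/2}\Psi_a .$$
By Lemma \ref{peak}(a),
\begin{equation}\label{term}
\|Q_a(p)\|\leq C\eps^N\delta^{1/2}R_a(p)^{-d-2N-2}.
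\end{equation}
With \eqref{sum}, this shows that the series converges locally uniformly
on $\Omega_\ell$ and proves \eqref{s1}. Next,
$$\ip{f(p)}{P(q)}=\sum_a\ip{f(p)-\T_af(p)}{Q_a(q)},$$
so \eqref{s2} follows from \eqref{term}, \eqref{sum} and
$R_a(p)\asymp R_a(q)$.

To prove \eqref{s3}, expand $\ip{P(p)}{P(q)}=\sum_{a,b}\ip{Q_a(p)}{Q_b(q)}$.
Pairs of neighbours contribute nothing. For the other pairs with $a\neq b$,
Lemma \ref{geom}(a) gives $R_a(p)R_b(q)\geq c\Lambda$. By \eqref{term} and
\eqref{sum} they contribute at most
$$C\eps^{2N}\delta\,\Lambda^{-1}\eps^{-4N}=C\eps\delta .$$
The terms with $a=b$ add up to
$$(\delta-\delta')\sum_a\frac{|Y_a|}{I_1}\ip{\Psi_a(p)}{\Psi_a(q)}
+\sum_a\frac{|Y_a|}{I_0}\phi_a(p)\overline{\phi_a(q)}\,
\ip{E_aV_a(p)}{V_a(q)} .$$
Replace $\ip{E_aV_a(p)}{V_a(q)}$ by $\E(p,q)$. By Lemmas \ref{taylor}(b)
and \ref{peak}(a) and by \eqref{sum}, this changes the sum by at most
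$C\delta(\ell/L)^d$. By \eqref{riem}, the resulting expression differs from
$\delta-\delta'+\E(p,q)$ by at most $C\eps\delta$.
\end{proof}

\section{Proof of main results}

\begin{proof}[\bf Proof of Theorems \ref{T1} and \ref{T2}]
In Theorem \ref{T1}, properness implies that $N'\geq N$ and that the
boundary values of $F$ lie in $Y'$. So in both theorems Lemma \ref{huang}
gives a point of $Y$ across which $F$ extends holomorphically.

Recall that a holomorphic function on a domain is determined by its
continuous boundary values on an open piece of a smooth boundary. By Lewy's
extension theorem, a CR function on a connected strongly pseudoconvex
hypersurface is likewise determined by its values on any nonempty open
subset. Hence the germ of $F$ at this point is nonconstant, and it suffices
to show that the germ is standard. After composing with automorphisms we
may assume that the point is $o$ and that $F(o)=o'$. We use the notation of
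Section 2.2.

\vskip 4pt
{\bf Step 1.} \emph{$\Phi$ does not depend on $\tau$.} Fix a small $x$,
and let $\psi(\tau)$ be a component of $\Phi(x,\tau)$. By Lemma \ref{alg},
$\psi$ is algebraic in $\tau$.

If $m\geq2$, the same lemma shows that $\psi$ is algebraic in $e^\tau$. If
$\psi$ were nonconstant, both $\tau$ and $e^\tau$ would be algebraic over
the field $\C(\psi)$. This is impossible, since they are algebraically
independent.

If $m=1$, we are in the situation of Theorem \ref{T1}, so $F$ is
holomorphic on $D$. The function $\psi$ is a component of $F(z,e^\tau)$ or
a quotient of two components. It therefore continues to a $2\pi i$-periodic
meromorphic function on the half-plane $2\,{\rm Re}\,\tau<-\|z\|^2$. Let
$A(\tau,\psi(\tau))=0$, with $A$ a nonzero polynomial. If $\tau_0$ is not a
pole, then $A(\cdot,\psi(\tau_0))$ vanishes on $\tau_0+2\pi i\mathbf Z$,
and hence identically. This can happen for only finitely many values
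$\psi(\tau_0)$, so $\psi$ is constant.

\vskip 4pt
{\bf Step 2.} \emph{The number $k$ of Lemma \ref{split} is an integer.} If
$m\geq2$, the matrix of Taylor coefficients of
$(1+u\cdot\eta)^k=1+h(x)\cdot\bar h(y)$ has rank at most $m'$. It contains
the diagonal matrix with entries $\binom kj$, $j\geq0$, as a submatrix. So
$k$ is an integer. If $m=1$, a component of $F(0,w)$ equals $e^T=w^k$ near
$w=1$. This component is holomorphic on the unit disc, so again $k$ is an
integer.

\vskip 4pt
{\bf Step 3.} \emph{The normal form.} In the original coordinates
$F=(g,W)$ with $W=e^T(1,h)$. For $p,q$ near $o$, Lemma \ref{split} says that
$$\ip{g(p)}{g(q)}=\ip{\sqrt kz}{\sqrt k\zeta},\qquad
\ip{W(p)}{W(q)}=\ip w\omega^k=\ip{H_k(w)}{H_k(\omega)} .$$
Two families of vectors with the same inner products differ by a linear
isometry between their spans. The values of $z$ and of $H_k(w)$ on an open
set span spaces of dimensions $n$ and $\binom{m+k-1}k$. Hence \eqref{dims}
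holds, and $F$ is $F_k$ followed by an element of
$\mathcal U(n')\times\mathcal U(m')$.
\end{proof}

Theorems \ref{T3} and \ref{T4} both follow from the next statement.

\begin{thm}\label{inner}
Let $n\geq0$, $m\geq1$, $n+m\geq2$ and $r\geq1$. There are an integer $\nu$
and a holomorphic mapping $f:D\to\B^\nu$, of class $C^r$ on $\overline D$,
such that $\|f\|=1$ on $Y$ and the first component of $f$ is a nonzero
multiple of $e^{w_1}$.
\end{thm}

\begin{proof}
We first fix $d=(4r+4)(3N+1)$. This fixes $c_0$ and all the constants $C$
of Section 2. Next let $\theta\in(0,1/2)$ be small in terms of these
constants, and put
$$\eps=\theta^{4r+4},\qquad\ell_j=\theta^j,\qquad\delta_j=\theta^{(4r+2)j}
\qquad(j\geq0).$$
Thus $\theta^d=\eps^{3N+1}$. Finally let $\nu=\nu(n,m,d,\eps)$ be as in
Lemma \ref{step}.

We construct holomorphic mappings $P_j:\Omega_{\ell_j}\to\C^\nu$ such that,
with
$$f_j=P_0+\dots+P_j,\qquad\E_j(p,q)=1-\delta_j-\ip{f_j(p)}{f_j(q)},$$
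we have
\begin{equation}\label{ind}
|P_j|_{\ell_j}\leq\eps^{-2N}\delta_j^{1/2},\qquad
[\E_j]_{\ell_j}\leq c_0\delta_j .
\end{equation}
Since $w_1$ is bounded on $\Omega_1$, the mapping
$P_0=(c\,e^{w_1},0,\dots,0)$ satisfies \eqref{ind} for small $c>0$.

Suppose that $P_0,\dots,P_j$ have been constructed. Put $L=\ell_j$ and
$\ell=\ell_{j+1}$. Apply Lemma \ref{taylor}(a) to each $P_i$ on its own
domain $\Omega_{\ell_i}$. This gives
$\|f_j-\T_af_j\|\leq\beta R_a^d$ on $\Omega_\ell$, where
\begin{align*}
\beta&=C\sum_{i=0}^j\eps^{-2N}\delta_i^{1/2}\theta^{d(j+1-i)}
=C\eps^{-2N}\theta^d\delta_j^{1/2}\sum_{i=0}^j\theta^{(d-2r-1)(j-i)}\\
&\leq2C\eps^{N+1}\delta_j^{1/2}.
\end{align*}
Let $P_{j+1}$ be the mapping given by Lemma \ref{step} for $f=f_j$,
$\E=\E_j$, $\delta=\delta_j$ and $\delta'=\delta_{j+1}$. By \eqref{s1},
$$|P_{j+1}|_{\ell_{j+1}}\leq C\eps^{-N}\theta^{-2r-1}\delta_{j+1}^{1/2}
\leq\eps^{-2N}\delta_{j+1}^{1/2}$$
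for small $\theta$. Furthermore,
\begin{align*}
\E_{j+1}(p,q)={}&\delta_j-\delta_{j+1}+\E_j(p,q)-\ip{P_{j+1}(p)}{P_{j+1}(q)}\\
&-\ip{f_j(p)}{P_{j+1}(q)}-\ip{P_{j+1}(p)}{f_j(q)} .
\end{align*}
By \eqref{s2}, \eqref{s3} and the symmetry of $M_\ell$,
$$[\E_{j+1}]_{\ell_{j+1}}\leq C\eps\delta_j=C\theta^2\delta_{j+1}
\leq c_0\delta_{j+1}$$
for small $\theta$. The conditions on $\theta$ do not involve $j$ or $\nu$,
so the induction is complete.

Let $Z\subset\overline D$ be compact. There is $c_Z>0$ such that, for all
$j$, the Euclidean balls of radius $c_Z\ell_j^2$ centred in $Z$ lie in
$\Omega_{\ell_j}$. By \eqref{ind} and Cauchy's estimates, the derivatives
of $P_j$ of order at most $r$ are bounded on $Z$ by a constant independent
of $j$ times
$$\delta_j^{1/2}\ell_j^{-2r}=\theta^j .$$
Hence $f=\sum_jP_j$ is holomorphic in $D$ and of class $C^r$ on
$\overline D$. Its first component is $c\,e^{w_1}$.

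For $p\in Y$ we have $(p,p)\in M_{\ell_j}$, so \eqref{ind} gives
$\big|1-\|f_j(p)\|^2\big|\leq2\delta_j$. Thus $\|f\|=1$ on $Y$. The maximum
principle on the fibres $z={\rm const}$ gives $\|f\|\leq1$ on $D$. The
inequality is strict because $f$ is not constant.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Take $f$ and $\nu$ from Theorem \ref{inner}, and let $\kappa_0=(m+1)\nu$.
Then $n'\geq n+\nu$ or $m'\geq m(\nu+1)$. In these two cases define,
respectively,
$$F(z,w)=\big((z,f,0),\,(e^{-1/2}w,0)\big),\qquad
F(z,w)=\big((z,0),\,2^{-1/2}(w,w\otimes f,0)\big).$$
Both mappings are embeddings and are of class $C^r$ on $\overline D$. They
satisfy
$$K'(F(p),F(p))=K(p,p)\,b(p),\qquad
b=e^{\|f\|^2-1}\quad\text{or}\quad b=\tfrac12(1+\|f\|^2).$$
Here $0<b<1$ on $D$ and $b=1$ on $Y$. So $F(D)\subset D'$ and
$F(Y)\subset Y'$. A sequence that leaves every compact subset of $D$ has a
subsequence along which either $\|z\|\to\infty$ or the points converge to
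a point of $Y$. Hence $F$ is proper.

If $F$ were standard, \eqref{power} would give $b(p)=K(p,p)^{k-1}$ for
$w\neq0$. Letting $p\to0$, we would get $b(0)\in\{0,1\}$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T4}]
Apply Theorem \ref{inner} with $n=0$ and $m=N$. The mapping
$w\mapsto2^{-1/2}(w,f(w))$ is a proper holomorphic embedding of $\B^N$ into
$\B^{N+\nu}$ and is of class $C^r$ on $\overline{\B^N}$. One of its
components is a nonzero multiple of $e^{w_1}$, so it is not rational.
\end{proof}

\end{document}
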